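\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\ep}{\hfill$\Box$\medskip}

\begin{document}

\title{Flat bands on covering manifolds:\\ instability under periodic perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small We study Schr\"odinger operators on a regular covering of a closed manifold with an arbitrary infinite deck group. Such operators may have square integrable eigenfunctions, that is, flat bands. We prove that this happens only in infinite codimension, both among periodic potentials and among the metrics of any conformal class. In particular, for a generic metric on a closed manifold with infinite fundamental group, the Laplacian on the universal covering has no eigenvalues. In place of a Bloch decomposition, the proof uses second order perturbation theory for an embedded eigenvalue of infinite multiplicity.}
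\end{quote}

\section{Introduction}

An electron in a perfect Euclidean crystal has no bound states. This is a theorem of Thomas \cite{Th}, proved by continuing the Bloch decomposition to complex quasimomenta. Periodic media with a noncommutative symmetry group have now been realized as hyperbolic lattices \cite{MR}, and their continuous model is familiar to geometers. It is the operator $-\Delta+V$ lifted from a closed manifold to an infinite regular covering. Any eigenvalue of this operator has infinite multiplicity and is called a flat band.

Flat bands do occur on coverings. Sunada asked whether the Laplacian on a noncompact universal covering can have eigenvalues, and examples, including simply connected ones, are given in \cite{KOS, Ko}. The general theorem on band structure \cite{BS} accordingly allows bands to degenerate to points. Even in Euclidean space there is an example with nonsmooth leading coefficients \cite{Fi}. In the other direction, eigenvalues have been excluded under special geometric assumptions -- see \cite{DG}, the survey \cite{Ku}, and, for regular hyperbolic tilings, \cite{Na}.

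This leaves the question whether a flat band can be stable, or whether a generic periodic perturbation always destroys it. For the group $\mathbb{Z}^d$, generic absence has been proved for periodic perturbations of the Landau Hamiltonian with rational flux \cite{Kl}, for periodic graphs \cite{FaK}, and recently for periodic elliptic operators in Euclidean space \cite{gen}. Bloch theory is available in all these settings. There are also results on coverings for random perturbations that are independent from cell to cell \cite{LPPV}, but these give up periodicity. To our knowledge, the question has remained open for general deck groups. Some care is called for, since discrete Laplacians on groups can have pure point spectrum \cite{GZ}.

Here we answer it for every infinite deck group and every dimension $n\geq2$, with no assumption on the curvature. The operators with a flat band form a set of infinite codimension, in the following sense. Given any finite-dimensional linear family of potentials or of conformal factors, a generic translate of the whole family contains no operator with an eigenvalue. Moreover, along an analytic curve of operators, either every member has an eigenvalue or at most countably many do.

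The mechanism is the lifting of a degeneracy, as in the proofs of generic simplicity on closed manifolds \cite{Al, Uh} and in Zelditch's work on finite coverings \cite{Ze}. In our case the eigenvalue need not be isolated, so the usual perturbation series is not available. Section~2 recalls the von Neumann trace, which gives the eigenspace a finite dimension. In Section~3 we use Siu's theorem \cite{Si} to show that the superlevel sets of this dimension are analytic. The underlying use of subharmonicity to study a density of states goes back to \cite{CS, Br}.

Section~4 contains the main step. If a flat band survived all perturbations satisfying finitely many conditions, its second order effective Hamiltonian would be confined to a finite-dimensional space. We test this with concentrated potentials having many vanishing moments, which see only the singularity of the Green function. This device is related to Henry's use of rapidly oscillating functions in transversality arguments \cite{Hen}. Unique continuation then forces the eigenspace to contain an irreducible representation of the deck group, which is impossible when the group is infinite. Section~5 combines this with Sard's theorem. Two technical proofs are deferred to the Appendix.

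We do not decide whether \emph{every} negatively curved metric is free of flat bands on the universal covering, and we make no claim about singular continuous spectrum. The exact statements are Theorem~\ref{curve}, Theorem~\ref{main} and their corollaries.

\section{Periodic Operators}

Throughout the paper we assume the following.

\medskip\noindent
{\bf H0:} {\it $M$ is a closed connected smooth manifold of dimension $n\geq2$, and $X\to M$ is a connected regular covering whose deck group $\Gamma$ is infinite.}
\medskip

Functions on $M$ are real valued, and we identify them with $\Gamma$-invariant functions on $X$. A \emph{periodic operator} is an operator
\begin{equation}
 H=-\Delta_g+q
\end{equation}
in $L^2(X)$, where $g$ is a smooth metric on $M$ and $q\in C^\infty(M)$. It is self-adjoint on the Sobolev space $\mathsf H^2(X)$. When the metric varies, we conjugate by the square root of the density of the volume with respect to a reference metric, so that all operators act in the same space. Convergence and analyticity of periodic operators refer to the norm of bounded maps $\mathsf H^2(X)\to L^2(X)$. The elliptic estimate
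\begin{equation}\label{ell}
 \|u\|_{\mathsf H^2}\leq C\,(\|Hu\|+\|u\|)
\end{equation}
holds locally uniformly in $H$.

Let $\cN$ be the von Neumann algebra of bounded operators in $L^2(X)$ that commute with $\Gamma$. Choose a fundamental domain and a real orthonormal basis $(e_l)$ of the square integrable functions supported in it. For $A\geq0$ in $\cN$ put
\begin{equation}\label{trace}
 \tau(A)=\sum_l\langle Ae_l,e_l\rangle ,
\end{equation}
and for $A\in\cN$ put $\|A\|_2=\tau(A^*A)^{1/2}$. We use two standard facts.

\medskip\noindent
1. The functional $\tau$ is a faithful normal semifinite trace, and it is finite on the spectral projections of a periodic operator for bounded intervals \cite{At}. If $P_1,P_2\in\cN$ are projections and some element of $\cN$ maps the range of $P_1$ injectively into that of $P_2$, then $\tau(P_1)\leq\tau(P_2)$.

\medskip\noindent
2. A closed densely defined operator $A$ affiliated with $\cN$ is called $\tau$-measurable if $\tau({\bf 1}_{(R,\infty)}(|A|))<\infty$ for some $R$. With sums and products understood as closures, these operators form a Hausdorff topological $*$-algebra for the topology of convergence in measure \cite{Ne, FK}. Convergence in norm or in $\|\cdot\|_2$ implies convergence in measure. A sequence tending to zero in measure still does so after multiplication by a norm bounded sequence. As in any Hausdorff topological vector space, finite-dimensional subspaces are closed.

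\medskip
We denote by $D(H)$ the trace of the projection onto $\ker H$. It is finite, and $E$ is an eigenvalue of $H$ if and only if $D(H-E)>0$.

\begin{lem}\label{usc}
Let $H_j\to H$ be periodic operators with kernel projections $P_j$ and $P$. Then $\|(1-P)P_j\|_2\to0$ and
\begin{equation}\label{dist}
 \|P-P_j\|_2^2=D(H)-D(H_j)+o(1).
\end{equation}
In particular, $D$ is upper semicontinuous.
\end{lem}
{\sl Proof:} By (\ref{ell}) we have $\|HP_j\|=\|(H-H_j)P_j\|\to0$. Hence $\|(1-Q_\eta)P_j\|\to0$ for $Q_\eta={\bf 1}_{[-\eta,\eta]}(H)$ and every $\eta>0$. For large $j$, the projection $Q_\eta$ is therefore injective on the range of $P_j$, so that $\tau(P_j)\leq\tau(Q_\eta)$. It follows that
\[
 \|(1-P)P_j\|_2^2\leq\|(1-Q_\eta)P_j\|^2\,\tau(Q_\eta)+\tau(Q_\eta-P).
\]
We let $j\to\infty$ and then $\eta\to0$ to get the first claim. It gives $\|PP_j\|_2^2=\tau(P_j)+o(1)$. Inserting this into $\|P-P_j\|_2^2=\tau(P)+\tau(P_j)-2\|PP_j\|_2^2$ yields (\ref{dist}). \ep

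\section{Analytic Families}

For matrices, a lower bound on the dimension of the kernel is expressed by the vanishing of minors. The next result is a substitute for this fact. It is proved in the Appendix.

\begin{prop}\label{siu}
Let $z\mapsto H_z$ be a real analytic family of periodic operators on an open set $O\subset\R^d$. Every point of $O\times\R$ has a neighborhood $\Omega\subset\C^{d+1}$ with closed complex analytic subsets $A_\delta\subset\Omega$, decreasing in $\delta>0$, with the following property. For $(z,E)\in\Omega$ with $z$ real,
\begin{equation}\label{Adelta}
 (z,E)\in A_\delta\quad\Longleftrightarrow\quad E\in\R\ \mbox{ and }\ D(H_z-E)\geq\delta .
\end{equation}
\end{prop}

Taking $E=0$, we see that the sets
\[
 Z_\delta=\{z\in O:\ D(H_z)\geq\delta\},\qquad\delta>0,
\]
are real analytic. Each is thus a countable union of smooth submanifolds \cite{BM}. A decreasing sequence of complex analytic sets is stationary on compact subsets \cite{Ch}, and $Z_{\delta_0}$ is the intersection of the $Z_\delta$ with $\delta<\delta_0$. Therefore
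\begin{equation}\label{rational}
 \mbox{near any given point, } Z_{\delta_0}=Z_\delta\ \mbox{ for some rational }\delta\in(0,\delta_0).
\end{equation}

With one parameter, the proposition gives a dichotomy.

\begin{thm}\label{curve}
Let $t\mapsto H_t$ be a real analytic family of periodic operators on an open interval $J$. Then either $H_t$ has eigenvalues for at most countably many $t$, or there are $\delta>0$ and a real analytic function $E:J\to\R$ such that $D(H_t-E(t))\geq\delta$ for all $t\in J$.
\end{thm}
{\sl Proof:} The sets $\Sigma_\delta=\{(t,E):D(H_t-E)\geq\delta\}$ are closed in $J\times\R$. If they are all discrete, the first alternative holds. Otherwise let $(t_0,E_0)$ be a nonisolated point of some $\Sigma_\delta$.

By (\ref{Adelta}), the germ of $A_\delta$ at this point does not contain the line $t=t_0$. It is thus a finite union of curves with Puiseux parametrizations
\[
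 t=t_0+s^p,\qquad E=E_0+\sum_{l\geq1}a_ls^l .
\]
Again by (\ref{Adelta}), $E$ is real whenever $s^p$ is real. Taking $s\in\R$ and $s\in e^{i\pi/p}\R$, we find that the $a_l$ are real and vanish unless $p$ divides $l$. So near each nonisolated point, $\Sigma_\delta$ is a finite union of graphs of real analytic functions.

Continue one such function $E$ to a maximal subinterval of $J$ over which its graph lies in $\Sigma_\delta$. Let $P_t$ project onto $\ker(H_t-E(t))$. Then
\[
 (E(s)-E(t))\,P_tP_s=P_t(H_s-H_t)P_s .
\]
Since $\tau(P_s)\geq\delta$, Lemma~\ref{usc} gives $\|P_tP_s\|_2/\|P_s\|_2\to1$ as $s\to t$. Together with (\ref{ell}) this implies $|E'|\leq C(1+|E|)$, with $C$ uniform on compact subsets of $J$.

If the maximal interval had an endpoint in $J$, the function $E$ would have a finite limit there, giving a nonisolated point of $\Sigma_\delta$. By the identity theorem, $E$ would agree with one of the finitely many branches through that point, and so could be continued further. Hence the interval is all of $J$. \ep

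The Laplacian on a symmetric space of noncompact type has no eigenvalues, by the Plancherel theorem \cite{Hel}. This excludes the second alternative for any family passing through it.

\begin{cor}
Let $(X,g_0)$ be a symmetric space of noncompact type and $M$ a closed manifold quotient of it. For every $V\in C^\infty(M)$, the operator $-\Delta_{g_0}+tV$ has no eigenvalues in $L^2(X)$ for all but countably many $t\in\R$. For every metric $g$ on $M$, the same holds for the Laplacian of $(1-t)g_0+tg$, $0\leq t\leq1$.
\end{cor}

On a general covering no such reference operator is known in advance, and we have to study the flat band itself.

\section{Splitting of a Flat Band}

In this section we fix a periodic operator $H=-\Delta_g+q$ whose kernel projection $P$ is nonzero. Let $S$ be the reduced resolvent, that is, the function of $H$ equal to $1/\lambda$ for $\lambda\neq0$ and to $0$ at $\lambda=0$. It is in general unbounded. It is $\tau$-measurable, however, because $\tau({\bf 1}_{[-1,1]}(H))<\infty$. We have $SHu=(1-P)u$ for $u\in\mathsf H^2(X)$.

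We call $W\in C(M)$ a \emph{preserving direction} if there are $Y\in C(M)$ and smooth potentials $q_t$, defined for small $t$, such that
\begin{equation}\label{pres}
 q_t=q+tW+t^2Y+o(t^2)\ \mbox{ in }C(M),\qquad D(-\Delta_g+q_t)\geq D(H).
\end{equation}
Such a direction satisfies the two conditions that formal perturbation theory predicts.

\begin{lem}\label{second}
If (\ref{pres}) holds, then $PWP=0$ and $PWSWP=PYP$.
\end{lem}
{\sl Proof:} Let $P_t$ project onto $\ker(-\Delta_g+q_t)$. By (\ref{dist}) and (\ref{pres}), $P_t\to P$ in $\|\cdot\|_2$. Write $q_t=q+t(W+tY_t)$, where $Y_t\to Y$ uniformly. Then $HP_t=-t(W+tY_t)P_t$. Multiplying on the left by $P$ and by $S$ we obtain, for $t\neq0$,
\[
 P(W+tY_t)P_t=0,\qquad (1-P)P_t=-tS(W+tY_t)P_t .
\]
The first identity gives $PWP=0$ in the limit. It can then be rewritten as $PW(1-P)P_t+tPY_tP_t=0$, and the second identity turns it into
\[
 PWS(W+tY_t)P_t=PY_tP_t .
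\]
It remains to take the limit in measure. \ep

We shall show that the preserving directions cannot have finite codimension. Suppose to the contrary that the following holds for some integer $k$.

\medskip\noindent
{\bf H1:} {\it There is a dense linear subspace $\mathcal D\subset C(M)$ such that every finite-dimensional subspace of $\mathcal D$ contains a subspace of codimension at most $k$ consisting of preserving directions.}
\medskip

We introduce the real vector space of first order effective Hamiltonians,
\[
 \cL=\{PYP:\ Y\in C(M)\}.
\]

\begin{lem}\label{closure}
Under H1 we have $\dim\cL\leq k$. Moreover, for any $W_1,\dots,W_r\in C(M)$ with $r>k$ there is a subspace $\Lambda\subset\R^r$ of dimension $r-k$ such that
\begin{equation}\label{inL}
 PWSWP\in\cL\qquad\mbox{for all }\ W=\sum_i\lambda_iW_i,\quad\lambda\in\Lambda .
\end{equation}
\end{lem}
{\sl Proof:} By Lemma~\ref{second}, the map $Y\mapsto PYP$ has rank at most $k$ on every finite-dimensional subspace of $\mathcal D$. Its rank is thus at most $k$ on $\mathcal D$ and, by continuity, on $C(M)$.

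For $W_i\in\mathcal D$, the second claim follows from H1 and Lemma~\ref{second}. In general we approximate the $W_i$ by elements of $\mathcal D$ and pass to a subsequence along which the subspaces $\Lambda$ converge in the Grassmannian. Condition (\ref{inL}) survives the limit, because $W\mapsto PWSWP$ is continuous from $C(M)$ to the topology of convergence in measure, in which $\cL$ is closed. \ep

To turn this into information about the eigenfunctions, we define for $x\in X$
\[
 U(x):L^2(X)\to\ell^2(\Gamma),\qquad (U(x)u)(\gamma)=(Pu)(\gamma x).
\]
On a small ball, interior elliptic estimates bound each derivative of $(Pu)\circ\gamma$ by its $L^2$ norm on a larger ball. Summing the squares over $\gamma$ shows that $U(x)$ is bounded and depends smoothly on $x$ in operator norm. Set
\begin{equation}\label{K}
 K(x,y)=\tfrac12\big(U(x)^*U(y)+U(y)^*U(x)\big).
\end{equation}
This is a self-adjoint element of $P\cN P$, symmetric in $x$ and $y$. Since $H$ has real coefficients, $K$ is annihilated by the differential expression $H$ acting in either variable. For a real function $u\in\ker H$,
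\begin{equation}\label{Kuu}
 \langle K(x,y)u,u\rangle=\sum_{\gamma\in\Gamma}u(\gamma x)u(\gamma y).
\end{equation}

First order perturbations see only $K(x,x)$. Second order perturbations reach all its values, as we prove in the Appendix.

\begin{prop}\label{kernel}
Under H1 we have $K(x,y)\in\cL$ for all $x,y\in X$.
\end{prop}

We can now bring in the assumption that $\Gamma$ is infinite.

\begin{prop}\label{split}
Assume H0. Then H1 does not hold for any periodic operator with a nonzero kernel and any $k$.
\end{prop}
{\sl Proof:} Suppose it does. By Proposition~\ref{kernel}, $K(x,y)=\sum_i\kappa_i(x,y)B_i$, where $(B_i)$ is a basis of $\cL$ and the $\kappa_i$ are real functions. Call an operator real if it commutes with complex conjugation. The projection $P$ is real.

Let $P_1\leq P$ be a real projection in $\cN$. We apply (\ref{Kuu}) to $u=P_1e_l$ and sum over $l$. The functions $e_l\circ\gamma$ form an orthonormal basis of $L^2(X)$. So by Parseval's identity, the sum on the right is the integral kernel of $P_1$. Using (\ref{trace}) on the left we get
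\[
 P_1(x,y)=\sum_i\tau(P_1B_iP_1)\,\kappa_i(x,y).
\]
All such projections therefore lie in a space of dimension at most $k$. At most $k$ nonzero ones can be mutually orthogonal, so there is a minimal nonzero one, which we again call $P_1$.

By the spectral theorem, every real self-adjoint element of $P_1\cN P_1$ is a multiple of $P_1$. If $A$ is a nonzero real element of this algebra, then $A^*A$ and $AA^*$ are positive multiples of $P_1$, so $A$ is invertible. The real elements thus form a real Banach division algebra, which has dimension at most four by the Gelfand--Mazur theorem. Hence $P_1\cN P_1$ is finite-dimensional and contains a minimal projection. The range of this projection is an irreducible subrepresentation $\pi$ of $L^2(X)$.

Since $L^2(X)$ is a multiple of the regular representation, $\pi$ is square integrable. Let $(v_i)$ be an orthonormal basis of its space. By the orthogonality relations \cite[Ch.~14]{Di}, there is $c>0$ such that the functions $\gamma\mapsto\sqrt c\,\langle\pi(\gamma)v_i,v_j\rangle$ are orthonormal in $\ell^2(\Gamma)$. Bessel's inequality for the indicator function of the identity gives $c\dim\pi\leq1$, so $\pi$ is finite-dimensional. But then
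\[
 \sum_{i,j}|\langle\pi(\gamma)v_i,v_j\rangle|^2=\dim\pi\qquad\mbox{for every }\gamma,
\]
and the left side is summable over $\gamma$. This is impossible for an infinite group. \ep

\section{Generic Absence of Eigenvalues}

We fix a metric $g$ and treat potentials and conformal factors together. Let $\Psi:C^\infty(M)\to C^\infty(M)$ be one of the two maps
\begin{equation}\label{Psi}
 \Psi(f)=f,\qquad\qquad
 \Psi(f)=\frac{\Delta_g\varphi}{\varphi}-e^{2f},\quad\varphi=e^{(n-2)f/2},
\end{equation}
and put $d(f)=D(-\Delta_g+\Psi(f))$. The function $d$ is upper semicontinuous by Lemma~\ref{usc}.

With the first choice, $E$ is an eigenvalue of $-\Delta_g+f$ if and only if $d(f-E)>0$. With the second choice and $g_f=e^{2f}g$, we have
\[
 e^{2f}\varphi\,(-\Delta_{g_f}-1)u=(-\Delta_g+\Psi(f))(\varphi u).
\]
By scaling, $E>0$ is an eigenvalue of $-\Delta_{g_f}$ if and only if $d(f+\frac12\log E)>0$. Zero is never an eigenvalue of a Laplacian on $X$, since $X$ is connected and has infinite volume.

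Both maps are real analytic on finite-dimensional affine subspaces. The derivative of the first is the identity, and that of the second is
\[
 \Psi'(f)v=e^{2f}\Big(\frac{n-2}{2}\,\Delta_{g_f}-2\Big)v .
\]
In both cases $\Psi'(f)$ is a continuous bijection of $C^\infty(M)$.

Besides Baire category, we measure the size of a set by means of random functions of the following kind.

\medskip\noindent
{\bf H2:} {\it The random function has the form $f_0+\sum_{j\geq1}\xi_j\phi_j$. Here $f_0\in C^\infty(M)$, the $\phi_j\in C^\infty(M)$ are linearly independent and span a dense subspace, the $\xi_j$ are independent real random variables with densities, and the series converges almost surely in $C^\infty(M)$.}
\medskip

For instance, the $\phi_j$ may be the Laplace eigenfunctions on $M$, and the $\xi_j$ may be uniformly distributed on intervals shrinking fast enough. In this way the random function can be confined to any prescribed neighborhood of $f_0$.

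Let $\cW_N$ be the span of $\phi_1,\dots,\phi_N$, and fix a subspace $\cE\subset C^\infty(M)$ of finite dimension $k$. We call $f$ \emph{$N$-persistent} if there is a $C^{2,1}$ map $a$ from a neighborhood of $0$ in $\cW_N$ to $\cE$ such that $a(0)=0$ and
\begin{equation}\label{persist}
 d(f+v+a(v))\geq d(f)
\end{equation}
on that neighborhood. Let $\cB_N$ be the set of $f$ with $d(f)>0$ that are not $N$-persistent.

\begin{lem}\label{sard}
The sets $\cB_N$ are Borel, and their union is $\{f:d(f)>0\}$. The set $\cB_N+\cE$ meets every translate of $\cW_N$ in a set of Lebesgue measure zero.
\end{lem}
{\sl Proof:} Consider the maps $a$ on the closed ball of radius $1/j$ with $a(0)=0$ and $C^{2,1}$ norm at most $j$. They form a compact set for uniform convergence. By upper semicontinuity, the set of pairs $(f,\delta)$ such that one of these maps satisfies $d(f+v+a(v))\geq\delta$ on the ball is closed. We take the union over $j$ and pull it back by the Borel map $f\mapsto(f,d(f))$. This shows that the $N$-persistent functions form a Borel set, and hence so does $\cB_N$.

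Suppose that $d(f)>0$ and that $f$ is $N$-persistent for every $N$. The kernel of $a'(0)$ has codimension at most $k$ in $\cW_N$. For $v$ in this kernel, the curve
\[
 q_t=\Psi(f+tv+a(tv))
\]
shows that $\Psi'(f)v$ is a preserving direction for $-\Delta_g+\Psi(f)$. So H1 holds with $\mathcal D=\Psi'(f)\bigcup_N\cW_N$, contrary to Proposition~\ref{split}. This proves the claim about the union.

Finally, fix $f_1$ and consider the sets
\[
 Z_\delta=\{(v,h)\in\cW_N\times\cE:\ d(f_1+v+h)\geq\delta\}.
\]
By Section~3, we can write each $Z_\delta$ with rational $\delta>0$ as a countable union of smooth submanifolds. By Sard's theorem, almost every $v_0\in\cW_N$ is a regular value for the projections of all these submanifolds to $\cW_N$.

Take such a $v_0$, and let $h_0\in\cE$ satisfy $\delta_0=d(f_1+v_0+h_0)>0$. By (\ref{rational}), the point $(v_0,h_0)$ lies on one of our submanifolds which near that point is contained in $Z_{\delta_0}$. Its projection is a submersion there. It therefore has a smooth local section $v_0+v\mapsto(v_0+v,h_0+a(v))$ with $a(0)=0$. This is (\ref{persist}) for $f=f_1+v_0+h_0$. Consequently $f_1+v_0\notin\cB_N+\cE$. \ep

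We arrive at the main result.

\begin{thm}\label{main}
Assume H0. Let $g$ be any smooth metric on $M$, and let $\cE\subset C^\infty(M)$ be a linear subspace of finite or countable dimension. Denote by $\mathcal G$ the set of $f\in C^\infty(M)$ such that none of the operators
\[
 -\Delta_g+f+h,\qquad -\Delta_{e^{2(f+h)}g},\qquad h\in\cE,
\]
has an eigenvalue in $L^2(X)$. Then $\mathcal G$ is a dense $G_\delta$ subset of $C^\infty(M)$, and every random function satisfying H2 belongs to $\mathcal G$ almost surely.
\end{thm}
{\sl Proof:} All the operators in question depend on $f$ through $f+\cE$, so we may add the constants to $\cE$ without changing $\mathcal G$. By taking countable intersections we may also assume that $\cE$ has finite dimension. The complement of $\mathcal G$ is then the union, over the two choices in (\ref{Psi}), of the sets
\[
 \{f:d(f)>0\}+\cE=\bigcup_N(\cB_N+\cE).
\]

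Each set $\cB_N+\cE$ is a continuous image of a Borel set, and is thus universally measurable. Conditionally on $(\xi_j)_{j>N}$, the law of the random function is absolutely continuous on a translate of $\cW_N$. By Lemma~\ref{sard} and Fubini's theorem, $\cB_N+\cE$ has probability zero. This proves the almost sure statement. Density follows, since the random function can be confined to any nonempty open set.

Lastly, $\{d>0\}+\cE$ is the union over $j\geq1$ of the sets
\[
 \{f:\ d(f+h)\geq1/j\ \mbox{ for some }h\in\cE\mbox{ with }\|h\|_\infty\leq j\},
\]
which are closed by compactness and upper semicontinuity. Hence $\mathcal G$ is a $G_\delta$. \ep

\begin{cor}\label{metrics}
Assume H0.

(i) The metrics on $M$ whose Laplacian has no eigenvalues in $L^2(X)$ form a dense $G_\delta$ in the space of all smooth metrics, and also in each conformal class. This applies in particular to the universal covering of any closed manifold of dimension $n\geq2$ with infinite fundamental group.

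(ii) Every continuous family of potentials, or of metrics in one conformal class, parametrized by a compact Hausdorff space can be approximated uniformly in the $C^\infty$ topology by a continuous family no member of which has an eigenvalue in $L^2(X)$.
\end{cor}
{\sl Proof:} The statement about a conformal class is the case $\cE=\{0\}$ of the theorem, and it implies density among all metrics. By Lemma~\ref{usc}, the metrics with $D(-\Delta_g-E)\geq1/j$ for some $|E|\leq j$ form a closed set. This completes (i). For (ii), a partition of unity approximates the given family of functions by one with values in a finite-dimensional space $\cE$. We add to it a small element of the corresponding set $\mathcal G$. \ep

\noindent{\bf Remark:} The examples of \cite{KOS, Ko} show that the exceptional sets need not be empty. Since negative curvature is an open condition, Corollary~\ref{metrics} shows that a generic negatively curved metric has no eigenvalues on the universal covering.

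\section{Appendix}

{\bf Proof of Proposition \ref{siu}:} Fix a real point $(z_0,E_0)$ and put
\[
 Q={\bf 1}_{[E_0-1,E_0+1]}(H_{z_0}),\qquad Q'=1-Q .
\]
The family $A=H_z-E$ extends holomorphically to $\zeta=(z,E)$ in a small complex ball $\Omega$ around this point. If the ball is small enough, $Q'AQ':Q'\mathsf H^2\to Q'L^2$ is invertible throughout it. We perform the Feshbach reduction
\[
 T=Q-(Q'AQ')^{-1}Q'AQ,\qquad F=AT=QAT .
\]
Then $F$ is a holomorphic function with values in the algebra $Q\cN Q$, on which $\tau$ is finite. We regard it as an operator in $QL^2(X)$. The maps $T$ and $Q$ are mutually inverse between $\ker F$ and $\ker A$, so the two kernel projections have the same trace.

For real $z$ and $u\in QL^2(X)$ we have $\langle Fu,u\rangle=\langle ATu,Tu\rangle$ and $\|Tu\|\geq\|u\|$. Taking imaginary parts gives
\begin{equation}\label{lower}
 \|F(z,E)u\|\geq|{\rm Im}\,E|\,\|u\|\qquad\mbox{for real }z .
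\end{equation}

Let $\psi(\zeta)=\tau(\log|F(\zeta)|)$. It is the decreasing limit as $\eta\downarrow0$ of the smooth functions $\psi_\eta=\frac12\tau(\log(F^*F+\eta))$. Along any complex line, with a prime denoting the complex derivative,
\[
 \partial\bar\partial\psi_\eta=\frac\eta2\,\tau\big((F^*F+\eta)^{-1}F'^*(FF^*+\eta)^{-1}F'\big)\geq0 .
\]
Hence $\psi$ is plurisubharmonic, cf.\ \cite{Br}, and it is not identically $-\infty$ by (\ref{lower}). Its Lelong number at a point $b$ is
\[
 \nu(b)=\liminf_{\zeta\to b}\frac{\psi(\zeta)}{\log|\zeta-b|}.
\]
Siu's theorem \cite{Si} states that for such a function the sets $A_\delta=\{\nu\geq\delta\}$, $\delta>0$, are complex analytic. It remains to check (\ref{Adelta}).

Let $b=(z,E)$ with $z$ real. If $E$ is not real, then $\psi$ is bounded near $b$ by (\ref{lower}), and $\nu(b)=0$.

Now let $E$ be real and put $D_b=D(H_z-E)$. We use the generalized singular values $s_r(F)$, $0<r<\tau(Q)$, which are the decreasing rearrangement of $|F|$ with respect to $\tau$. They satisfy \cite{FK}
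\[
 \psi=\int_0^{\tau(Q)}\log s_r(F)\,dr,\qquad |s_r(F_1)-s_r(F_2)|\leq\|F_1-F_2\| .
\]
The values $s_r(F(b))$ vanish precisely on a final interval of length $D_b$. So $\psi(\zeta)\leq D_b\log|\zeta-b|+C$ near $b$, which gives $\nu(b)\geq D_b$.

Conversely, let $\eps>0$ and $\zeta=(z,E+i\eta)$ with $\eta>0$ small. All the $s_r(F(\zeta))$ are at least $\eta$ by (\ref{lower}). For $r<\tau(Q)-D_b-\eps$ they are bounded below by a positive constant independent of $\eta$. Thus $\psi(\zeta)\geq(D_b+\eps)\log\eta-C_\eps$, and $\nu(b)\leq D_b+\eps$. We conclude that $\nu(b)=D_b$. \ep

\noindent
{\bf Proof of Proposition \ref{kernel}:} The space $\cL$ is a finite-dimensional subspace of the real Banach space of self-adjoint elements of $P\cN P$. Let $\Pi$ be a bounded real linear idempotent on this space with kernel $\cL$, and put $\widetilde K=\Pi K$. We assume that $\widetilde K\not\equiv0$ and derive a contradiction.

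\medskip
{\sl The leading term.} The function $\widetilde K(\cdot,y)$ solves the equation $Hu=0$ on the connected manifold $X$. By the strong unique continuation theorem \cite{Ar}, a solution vanishing to infinite order at a point vanishes identically. We apply this after composing with bounded linear functionals. It shows that
\[
 m=\min_{y\in X}\ \big(\mbox{order of vanishing of }\widetilde K(\cdot,y)\mbox{ at }y\big)
\]
is finite.

Let $h_y$ be the Taylor polynomial of degree $m$ of $\widetilde K(\cdot,y)$ at $y$. It is a homogeneous polynomial on $T_yX$, and it depends continuously on $y$. We can thus find a bounded real linear functional $\ell$ and a nonempty open set of points $y$ at which $\ell(h_y)\neq0$.

Choose $r=2k+1$ such points $y_1,\dots,y_r$ with distinct images in $M$, and write $h_i=h_{y_i}$. In normal coordinates centered at $y_i$, Taylor's formula in the first variable gives
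\begin{equation}\label{taylor}
 \widetilde K(\eps x,\eps y)=\eps^mh_i(x-y)+O(\eps^{m+1})
\end{equation}
in operator norm, locally uniformly in $x,y\in\R^n$. The polynomial $h_i$ is even because $\widetilde K$ is symmetric. It is harmonic for the Euclidean Laplacian, being the leading term of a solution of $Hu=0$.

\medskip
{\sl The test functions.} Let $\Phi$ be the fundamental solution of $-\Delta$ in $\R^n$. It is a multiple of $|x|^{2-n}$ for $n\geq3$, and of $\log|x|$ for $n=2$. Call a real function $w\in C_c^\infty(\R^n)$ admissible if all its moments of order at most $m+2$ vanish. We claim that for each $i$ there is an admissible $w_i$ such that
\begin{equation}\label{Li}
 L_i=\iint w_i(x)w_i(y)\,\Phi(x-y)\,h_i(x-y)\,dx\,dy
\end{equation}
satisfies $\ell(L_i)\neq0$.

Indeed, put $p=\ell(h_i)$, a nonzero even harmonic polynomial. If the claim failed, then by polarization the form $\iint w(x)w'(y)(\Phi p)(x-y)\,dx\,dy$ would vanish for all admissible $w$ and $w'$. Any derivative of order $m+3$ of a test function is admissible. So all derivatives of order $2m+6$ of $\Phi p$ would vanish, and $\Phi p$ would be a polynomial. For $n=2$ and for odd $n$ this is impossible, since $\Phi$ is not a rational function. For even $n\geq4$ it would make $p$ divisible by $|x|^2$, which a nonzero harmonic polynomial never is.

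\medskip
{\sl Localization of the reduced resolvent.} Choose balls $\mathsf B_i$ centered at the $y_i$ so small that all their $\Gamma$-translates are disjoint and the Dirichlet realization of $H$ on each of them is strictly positive. Let $G_i(x,y)$ be the Green function on $\mathsf B_i$. It is real, symmetric, and smooth off the diagonal. By the standard parametrix construction, in normal coordinates,
\begin{equation}\label{green}
 \eps^{n-2}G_i(\eps x,\eps y)-c_{i,\eps}\to\Phi(x-y)\qquad\mbox{in }L^1_{\rm loc}(\R^{2n}).
\end{equation}
Here the constants $c_{i,\eps}$ are zero for $n\geq3$ and $O(|\log\eps|)$ for $n=2$.

Let $G\in\cN$ be the direct sum of the Dirichlet inverses on all the balls $\gamma\mathsf B_i$, extended by zero elsewhere. Let $\chi$ be a smooth periodic function supported inside these balls and equal to one near their centers. For small $\eps$, define a periodic function $W_{i,\eps}$ supported in the translates of $\mathsf B_i$ by
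\[
 W_{i,\eps}\,d{\rm vol}_g=w_i(x/\eps)\,dx\qquad\mbox{on }\mathsf B_i .
\]
We put $W=\sum_i\lambda_iW_{i,\eps}$. All the estimates below are uniform for $\lambda$ in a bounded subset of $\R^r$, and $\|W\|_\infty$ is then bounded.

We have
\[
 H\chi GW=W+RW,\qquad R=[H,\chi]G\in\cN .
\]
Multiplying by $PWS$ on the left and by $P$ on the right, and using $W\chi=W$, we obtain
\begin{equation}\label{local}
 PWSWP=PWGWP-(PWP)\,\chi GWP-PWS\,(RWP).
\end{equation}

The factors in parentheses are small. First,
\[
 PW_{i,\eps}P=\int w_i(x/\eps)\,U(x)^*U(x)\,dx=O(\eps^{n+m+3})
\]
in norm, by Taylor's formula and the vanishing of the moments. Next, the coefficients of $[H,\chi]$ vanish near $y_i$. The kernel $R(x,y)$ on $\mathsf B_i\times\mathsf B_i$ is therefore smooth in $y$ near $y_i$, with derivatives bounded uniformly in $x$. For the same reason as before,
\[
 \|RW_{i,\eps}P\|\leq C\sup_{x\in\mathsf B_i}\Big\|\int R(x,y)\,w_i(y/\eps)\,U(y)\,dy\Big\|=O(\eps^{n+m+3}).
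\]
Since $S$ is a fixed $\tau$-measurable operator, the last two terms of (\ref{local}), divided by $\eps^{n+m+2}$, tend to zero in measure.

\medskip
{\sl The limit.} By the symmetry of $G_i$, the remaining term is
\[
 PWGWP=\sum_i\lambda_i^2\iint w_i(x/\eps)w_i(y/\eps)\,G_i(x,y)\,K(x,y)\,dx\,dy .
\]
Replacing $K$ by $\widetilde K$ changes it by an element of $\cL$. We rescale the variables and insert (\ref{taylor}) and (\ref{green}). When $n=2$, the constant $c_{i,\eps}$ contributes only $O(\eps|\log\eps|)$ after rescaling, because $w_i$ annihilates polynomials of degree $m$. Altogether,
\begin{equation}\label{limit}
 \eps^{-(n+m+2)}PWSWP\ \in\ \sum_i\lambda_i^2L_i+\cL+o(1),
\end{equation}
where $o(1)$ tends to zero in measure.

For each $\eps$, Lemma~\ref{closure} applied to $W_{1,\eps},\dots,W_{r,\eps}$ provides a subspace $\Lambda_\eps\subset\R^r$ of dimension $r-k=k+1$ on which the left side of (\ref{limit}) belongs to $\cL$. Along a sequence $\eps\to0$, these subspaces converge to a subspace $\Lambda$ of the same dimension. Every $\lambda\in\Lambda$ is a limit of vectors from the $\Lambda_\eps$, and $\cL$ is closed for convergence in measure. Hence $\sum_i\lambda_i^2L_i\in\cL$ for all $\lambda\in\Lambda$.

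By (\ref{Li}) this sum also lies in the range of $\Pi$, so it is zero. Thus the nondegenerate quadratic form $\sum_i\ell(L_i)\lambda_i^2$ on $\R^{2k+1}$ vanishes on a subspace of dimension $k+1$, which is impossible. Therefore $\widetilde K\equiv0$, that is, $K(x,y)\in\cL$ for all $x$ and $y$. \ep

\end{document}
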